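\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,a4,mathptmx}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\M}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gf}{\mathfrak f}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\be}{\mathbf e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Gal}{\operatorname{Gal}}
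\newcommand{\Res}{\operatorname{Res}}
\newcommand{\N}{\mathrm N}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{The average order at $s=1$ of modular $L$-functions with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $L$-function of a modular abelian variety $A_f/\Q$ is expected to vanish at $s=1$ only rarely, unless its functional equation forces a zero. We prove this for the weight $2$ newforms with complex multiplication by a given imaginary quadratic field. The average of $\ord_{s=1}L(f,s)$ over the newforms whose Hecke character has conductor $\gm$ tends to $0$ as the norm of $\gm$ grows. There is no condition on $\gm$ and no average over it. As a consequence, the analytic rank of a CM elliptic curve over its $m$-division field is $o(1)$ times the degree of the field. For prime $m$ we save a power, also for the Mordell--Weil rank.
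\end{abstract}

\section{Introduction}

Fix an imaginary quadratic field $\K$, and let $f$ be a newform of weight $2$ with complex multiplication (CM) by $\K$. Its $L$-function is that of a Hecke character $\psi$ of some conductor $\gm$:
$$
L(f,s)=L(\psi,s)=\prod_{\gp\nmid\gm}\frac1{1-\psi(\gp)\N\gp^{-s}}\,.
$$
By the Birch and Swinnerton-Dyer conjecture, the orders at $s=1$ of this function and of its Galois conjugates should add up to the rank of $A_f(\Q)$.

In \cite{GJL}, Gonz\'alez, Jim\'enez-Urroz and Lario crop the Euler product of $L(f,s)$ to the primes that split completely in the splitting field $\LL$ of $A_f$. They relate its behaviour at $s=1$ to $\ord_{s=1}L(f/\LL,s)/[\LL:\Q]$, which is an average of orders of twists of $\psi$. This leaves open the size of such averages. Moreover, to return to $L(f,s)$ they have to assume that its order is invariant under Galois conjugation.

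The goal of this article is to determine the average order in the set $\Psi(\gm)$ of all characters $\psi$ of conductor $\gm$. We prove that
\begin{equation}\label{main}
\frac1{|\Psi(\gm)|}\sum_{\psi\in\Psi(\gm)}\ord_{s=1}L(\psi,s)\longrightarrow0
\end{equation}
as $\N\gm\to\infty$ through all ideals for which $\Psi(\gm)$ is non-empty. Thus Galois invariance and the rank part of the Birch and Swinnerton-Dyer conjecture hold for almost all $\psi$ of each large conductor. For an elliptic curve $E/\Q$ with CM by $\K$ and its division fields $\LL_m=\K(E[m])$, we obtain
$$
\ord_{s=1}L(E/\LL_m,s)=o([\LL_m:\Q])\,,\qquad \rank E(\LL_p)\ll p^{2-\kappa}\,.
$$
Here $m$ runs over all integers, $p$ runs over the primes, $[\LL_p:\Q]\asymp p^2$, and $\kappa>0$ is absolute.

Two methods are in use for a family of given conductor. The first compares two mollified moments, as in \cite{IS}, and yields a positive proportion of non-zero values. The second, due to Rohrlich \cite{Ro84}, averages over one Galois orbit, all of whose members vanish together. He applied it to CM forms in \cite{Ro88}, for characters ramified at a fixed finite set of primes. Chinta \cite{Ch} added a mollifier and treated the twists of an elliptic curve by Dirichlet characters of prime conductor $q$ and order at least $q^{7/8+\varepsilon}$. This exponent was lowered to $45/52$ in \cite{DK} and to $7/10$ in \cite{Sh26}. All these arguments need an orbit of size a large power of the conductor. For a general $\gm$ no such orbit exists, since the exponent of the ray class group can be $(\N\gm)^{o(1)}$ (cf.~\cite{EPS}). We know of no earlier result of density one for these $L$-functions that is valid for every conductor.

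We use only a bounded number of conjugates of each $\psi$, and show that their mollified $L$-values are almost uncorrelated as $\psi$ varies. Their mean is then close to $1$ for most $\psi$, whereas it is $0$ if $L(\psi,1)=0$. These correlations are analogues of the toroidal averages of Dirichlet $L$-functions studied by Fouvry, Kowalski and Michel \cite{FKM}. The conjugates are taken under powers of the Frobenius at a small prime $\ell$, chosen so that the ray class group has a small $\ell$-part. We do not obtain the corresponding theorem for Dirichlet twists of non-CM forms; see Remark~\ref{nonCM}.

The article is organized as follows. Section~2 fixes notation and collects the properties of $\Psi(\gm)$. Section~3 introduces the mollifier and shows that the orders are bounded in mean square. Section~4 selects the Galois conjugations. The main results, Theorems~\ref{T1} and~\ref{T2}, are proved in Section~5 together with their applications.

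\section{Modular $L$-functions with complex multiplication}

Let $\cO$, $D$ and $h$ be the ring of integers, the discriminant and the class number of $\K\subset\C$. For an integral ideal $\gm$ we put
$$
Q=\N\gm\,,\qquad \cL=\log Q\,,\qquad G=(\cO/\gm)^*,
$$
and we always take $Q$ large. Unless otherwise indicated, implied constants depend only on $\K$. We write $Q^{o(1)}$ for a quantity that is $O_\nu(Q^\nu)$ for each $\nu>0$. Examples are the number of divisors of an ideal of norm at most $Q^{2}$, and $C^{\omega(\gm)}$ for fixed $C$, where $\omega$ counts prime divisors.

Let $I(\gm)$ be the group of fractional ideals prime to $\gm$. The set $\Psi=\Psi(\gm)$ consists of the homomorphisms $\psi:I(\gm)\to\C^*$ such that $\psi(\alpha\cO)=\alpha\,\eta(\alpha)$ for a primitive character $\eta$ of $G$. We assume $\Psi\ne\emptyset$. Each $\psi$ gives a newform $\sum\psi(\ga)q^{\N\ga}$ in $S_2(\Gamma_1(|D|Q))$. Every weight $2$ newform with CM by $\K$ arises from exactly one pair $(\gm,\psi)$. We write $\xi(\ga)=\psi(\ga)/\sqrt{\N\ga}$ for the associated unitary character, extended by zero. For a function $F$ on $\Psi$, we denote its mean by $\langle F\rangle$ and put $\|F\|=\langle|F|^2\rangle^{1/2}$.

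By Hecke (see \cite[\S3.3]{Mi}), $L(\psi,s)$ is entire, has polynomial growth in vertical strips and satisfies
\begin{equation}\label{fe}
L(\psi,1+s)=W(\psi)\Bigl(\frac{|D|Q}{4\pi^2}\Bigr)^{-s}\frac{\Gamma(1-s)}{\Gamma(1+s)}\,L(\overline\psi,1-s)\,.
\end{equation}
The root number has absolute value $1$ and is given by
\begin{equation}\label{root}
W(\psi)=w_0\,\xi(\gc_0)\frac{\tau(\eta)}{\sqrt Q}\,,\qquad \tau(\eta)=\sum_{x\in G}\eta(x)\be(x)\,,
\end{equation}
where the constant $w_0$, the ideal $\gc_0\in I(\gm)$ and the primitive additive character $\be$ of $\cO/\gm$ do not depend on $\psi$. We put $r(\psi)=\ord_{s=1}L(\psi,s)$. One has $r(\psi)\ll\cL$ by \cite[Proposition 5.7]{IK}.

The group $\Gal(\overline\Q/\K)$ permutes $\Psi$ through ${}^\sigma\psi=\sigma\circ\psi$. By Shimura \cite[Theorem~1]{Shi},
\begin{equation}\label{shimura}
L(\psi,1)=0\quad\Longleftrightarrow\quad L({}^\sigma\psi,1)=0\,.
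\end{equation}
An {\it exponent} of $\sigma$ is an integer $j>0$ such that $\sigma(\zeta)=\zeta^j$ whenever $\zeta^{h|G|}=1$. Conjugation by $\sigma$ replaces $\eta$ with $\eta^j$. The quotient of two elements of $\Psi$ has order dividing $h|G|$. Hence the unitary character ${}^\sigma\xi$ of ${}^\sigma\psi$ satisfies
\begin{equation}\label{conj}
{}^\sigma\xi(\ga)=\lambda_\sigma(\ga)\,\xi(\ga^j)\,,
\end{equation}
where $\lambda_\sigma(\ga)$ has absolute value $1$ and does not depend on $\psi$.

For $\gd\mid\gm$ and $\ga,\gb\in I(\gm)$, we write $\ga\sim_\gd\gb$ if these ideals lie in the same ray class mod $\gd$.

\begin{lema}\label{family}
The following hold.
\begin{itemize}
\item[(i)] $Q/|\Psi|\le Q^{o(1)}$.
\item[(ii)] For $\gn\in I(\gm)$,
$$|\langle\xi(\gn)\rangle|\le Q^{-1+o(1)}\sum_{\gd\mid\gm,\ \gn\sim_\gd\cO}\N\gd\,.$$
\item[(iii)] If $\ga$ is integral and $\N\ga\le y$, there are $O(y/\N\gd)$ integral ideals $\gb\ne\ga$ with $\N\gb\le y$ and $\gb\sim_\gd\ga$.
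\item[(iv)] For any complex numbers $a(\ga)$,
$$\Bigl\|\sum_{\N\ga\le Q^{0.92}}a(\ga)\xi(\ga)\Bigr\|^2\ll\sum|a(\ga)|^2.$$
\end{itemize}
\end{lema}

\pf The number of primitive characters of $G$ is multiplicative in $\gm$. Being non-zero, it is at least $4^{-\omega(\gm)}Q$. Such a character $\eta$ comes from $h$ elements of $\Psi$ if $u\eta(u)=1$ for all $u\in\cO^*$, and from none otherwise. For $u\ne1$, the sum of $\eta(u)$ over all primitive $\eta$ is $\sum_{\gd\mid(\gm,u-1)}\mu(\gm/\gd)\varphi(\gd)=O(1)$. Averaging over $u$ gives (i).

The characters $\psi$ of conductor dividing $\gd$, if there are any, form a coset of the dual of the ray class group mod $\gd$. This group has order at most $h\N\gd$. So (ii) follows from M\"obius inversion and (i).

In (iii), write $\gb=\gamma\ga$ with $\gamma\equiv1\pmod\gd$. Then $\gamma-1$ is a non-zero element of $\gd\ga^{-1}$ of norm at most $4y/\N\ga$. It remains to note that a fractional ideal $\gc$ has $O(x/\N\gc)$ non-zero elements of norm at most $x$.

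Finally, by (ii) and (iii), the off-diagonal terms in (iv) contribute at most $Q^{-0.08+o(1)}\sum|a(\ga)|^2$. \fin

\section{First approach: mollifying the $L$-function}

Fix smooth probability densities $\rho_0$ and $\rho_1$, supported on $[1/200,1/100]$ and $[7/8,9/10]$ respectively. For $i=0,1$ and any $c>0$, put
$$
H_i(u)=\int\rho_i(t)Q^{tu}\,dt\,,\qquad F_i(y)=\int_{Q^t>y}\rho_i(t)\,dt=\frac1{2\pi i}\int_{(c)}y^{-u}H_i(u)\frac{du}u\,.
$$
Integration by parts gives, for every $k$,
\begin{equation}\label{H}
H_i(u)\ll_k(1+|u|\cL)^{-k}\max_{t\in\operatorname{supp}\rho_i}Q^{t\Re u}.
\end{equation}
For $|s|\le1/10$, we consider the following functions on $\Psi$:
$$
M(s)=\sum_\ga\frac{\mu(\ga)\xi(\ga)F_0(\N\ga)}{\N\ga^{1/2+s}},\quad
S(s)=\sum_\ga\frac{\xi(\ga)F_1(\N\ga)}{\N\ga^{1/2+s}},\quad
T(s)=\sum_\ga\frac{\overline{\xi(\ga)}\,V_s(\N\ga)}{\N\ga^{1/2}},
$$
where
$$
V_s(y)=\frac1{2\pi i}\int_{(c)}\Bigl(\frac{|D|Q}{4\pi^2y}\Bigr)^{v-s}\frac{\Gamma(1+v-s)}{\Gamma(1-v+s)}H_1(-v)\frac{dv}v\,.
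$$
By (\ref{H}), we have $V_0(y)\ll1$ for $y\geq1$, and
\begin{equation}\label{V}
V_s(y)\ll_c(Q^{1/8}/y)^c\,(y/Q)^{\Re s}\qquad(c\ge1).
\end{equation}
Integrate $L(\psi,1+s+u)H_1(u)/u$ on $\Re u=2$, move the line to $\Re u=-2$ and apply (\ref{fe}). This gives
\begin{equation}\label{afe}
L(\psi,1+s)=S(s)+W(\psi)T(s)\,.
\end{equation}
Moreover,
$$
S(s)M(s)=\sum_\ga\frac{c(\ga)\xi(\ga)}{\N\ga^{1/2+s}}\,,\qquad c(\ga)=\sum_{\gd\gb=\ga}\mu(\gd)F_0(\N\gd)F_1(\N\gb)\,.
$$
Here $c(\cO)=1$, and the other coefficients vanish unless $Q^{1/200}<\N\ga\le Q^{0.91}$.

Since only a bounded number of conjugates will be available, the mean squares must be bounded with no loss of logarithms. We use the Fourier treatment of smooth sieve weights, as in \cite[Appendix~D]{GT}.

\begin{lema}\label{euler}
If $\Re z,\Re z'\ge1/\cL$, then
$$
\sum_\ga\frac1{\N\ga}\Bigl|\sum_{\gd\gb=\ga}\mu(\gd)\N\gd^{-z}\N\gb^{-z'}\Bigr|^2\ll(1+|z-z'|\cL)^4.
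$$
\end{lema}

\pf The inner sum is multiplicative. At a power of $\gp$, its absolute value is at most
$$|\N\gp^{-z'}-\N\gp^{-z}|\le\N\gp^{-1/\cL}\min(2,|z-z'|\log\N\gp).$$
So the logarithm of the left hand side is at most
$$
O(1)+\sum_\gp\frac{\min(2,|z-z'|\log\N\gp)^2}{\N\gp^{1+2/\cL}}\,.
$$
By Mertens' estimates, the primes with $\log\N\gp\le1/|z-z'|$ or $\log\N\gp\ge\cL$ contribute $O(1)$. The others contribute at most $4\log(1+|z-z'|\cL)+O(1)$. \fin

\begin{prop}\label{moll}
With the above notation:
\begin{itemize}
\item[(i)] $\sum_\ga c(\ga)^2/\N\ga\ll1$.
\item[(ii)] If $Q^{1/4}\le y\le Q^{3/4}$, then $\sum_{y<\N\ga\le2y}c(\ga)^2/\N\ga\ll1/\cL$.
\item[(iii)] $\|T(s)M(s)\|^2\ll Q^{3|s|}$ for $|s|\le1/10$, and $\|T(t)M(t)\|^2\ll Q^{-t}$ for $0\le t\le1/10$.
\end{itemize}
\end{prop}

\pf Write $F_0$ and $F_1$ as integrals on the line $\Re u=1/\cL$. Then (i) follows from Minkowski's inequality, Lemma~\ref{euler} and (\ref{H}).

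In the range of (ii) we have $c(\ga)=\sum_{\gd\mid\ga}\mu(\gd)F_0(\N\gd)$. The number of ideals of norm at most $x$ is a constant times $x$, plus $O(x^{1/2})$. Expanding the square, we get
$$
\frac1y\sum_{y<\N\ga\le2y}c(\ga)^2=\gamma+O(y^{-1/2}Q^{1/50})=\gamma+O(Q^{-1/10}),
$$
with $\gamma$ independent of $y$. There are $\gg\cL$ disjoint intervals of this kind, so (i) forces $\gamma\ll1/\cL$.

For (iii), note that $|TM|=|\overline TM|$ and write $\overline{T(s)}M(s)=\sum c_s(\ga)\xi(\ga)\N\ga^{-1/2}$. By (\ref{V}), the terms with $\N\ga>Q^{1/2}$ contribute $O(1/Q)$. By Lemma~\ref{family}(iv), it suffices to bound $\sum|c_s(\ga)|^2/\N\ga$. Take the integrals defining $F_0$ and $V_s$ on the lines
$$
\Re u=\max(-\Re s,0)+1/\cL\,,\qquad\Re v=\max(\Re s,0)+1/\cL\,.
$$
There the quotient of gamma functions is $O(1+|v|)$, and Lemma~\ref{euler} applies with $z=s+u$ and $z'=\overline{v-s}$. By Minkowski's inequality and (\ref{H}),
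$$
\Bigl(\sum_\ga\frac{|c_s(\ga)|^2}{\N\ga}\Bigr)^{1/2}\ll(1+|s|\cL)^2\cdot
\begin{cases}Q^{-7\Re s/8}&\text{if }\Re s\ge0,\\ Q^{1.01|s|}&\text{if }\Re s\le0.\end{cases}
$$
Both estimates follow. \fin

Jensen's formula now controls the multiplicities, in the manner of Kowalski and Michel \cite{KM}.

\begin{coro}\label{square}
One has $\langle r^2\rangle\ll1$.
\end{coro}

\pf Put $\Phi(s)=L(\psi,1+s)M(s)$. By (\ref{afe}), Proposition~\ref{moll} and Lemma~\ref{family}(iv),
$$
\|\Phi(s)\|^2\ll Q^{3|s|}\quad(|s|\le1/10),\qquad\|\Phi(t)-1\|^2\ll Q^{-t/100}\quad(0\le t\le1/10).
$$
Let $0<t\le1/30$. If $|\Phi(t)|\ge1/2$, Jensen's formula and the concavity of the logarithm give
$$
4^{r(\psi)}\le4\int_0^1|\Phi(t+2te^{2\pi i\theta})|^2\,d\theta\,.
$$
Hence the proportion of $\psi$ with $r(\psi)\ge k$ is $O(Q^{-t/100}+4^{-k}Q^{9t})$. If $2\le 2^k\le Q^{3/10}$, we choose $Q^{9t}=2^k$ and obtain $O(2^{-k/900})$. For larger $k$ the proportion is $O(Q^{-1/3000})$, and we conclude using $r(\psi)\ll\cL$. \fin

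\section{Choosing the Galois conjugations}

Let $\delta>0$, and let $\sigma\in\Gal(\overline\Q/\K)$ have exponent $j$. We say that $\sigma$ is {\it $\delta$-mixing} if the following hold for every $\gd\mid\gm$ and every $u\in(\cO/\gd)^*$, with $R=\N\gd$.
\begin{itemize}
\item[(M1)] For $y\geq1$, there are at most $Q^\delta(y^2/R+R^{1/2})$ pairs $\alpha,\beta\in\cO$, prime to $\gd$ and of norm at most $y$, such that $\beta\equiv u\alpha^j\pmod\gd$.
\item[(M2)] For every primitive additive character $\be$ of $\cO/\gd$,
$$\Bigl|\sum_{x\in(\cO/\gd)^*}\be(x-ux^j)\Bigr|\le Q^\delta R^{4/5}.$$
\end{itemize}
To construct such elements we need two lemmas of classical type.

\begin{lema}\label{local}
Let $e\ge2$ and $\gq=\gp^n$. Let $\be$ be a primitive additive character and $\chi$ a multiplicative character mod $\gq$. For $a,b\in\cO$ put
$$
Z=\sum_{x\in(\cO/\gq)^*}\chi(x)\be(ax+bx^e)\,.
$$
\begin{itemize}
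\item[(i)] If $\chi=1$ and $a,b$ are not both in $\gp$, then $Z\ll_e\N\gq^{1/2}$.
\item[(ii)] If $b\notin\gp$, then $Z\ll_e\N\gq^{4/5}$.
\end{itemize}
\end{lema}

\pf Call $\gp$ good if its residue characteristic exceeds $e$. The other primes have norm $O_e(1)$. For $n=1$, both claims follow from Weil's bound $|Z|\le e\N\gp^{1/2}$ at good primes \cite{We}.

Let $n\ge2$ and $m=\lfloor n/2\rfloor$. There is $c\in\cO$ with $\chi(1+t)=\be(ct)$ for $t\in\gp^{n-m}$, and we take $c=0$ if $\chi=1$. Replace $x$ with $x(1+t)$ and average over these $t$. This restricts the sum to the solutions of
$$
P(x):=c+ax+ebx^e\equiv0\pmod{\gp^m}.
$$

In case (i) there are no unit solutions unless $b\notin\gp$. In that case $ex^{e-1}$ is determined mod $\gp^m$, so the solutions fill $O_e(1)$ classes mod $\gp^m$. This suffices if $n$ is even or $\gp$ is not good. Otherwise $n=2m+1$. On the class $x(1+t)$, $t\in\gp^m$, the phase is a constant plus $P(x)t+\binom e2bx^et^2$. The sum over the class is $\N\gp^m$ times a non-degenerate quadratic Gauss sum mod $\gp$, which proves (i).

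In case (ii), let $v$ be the valuation of $e\binom e2$ at $\gp$. Let $x_1,x_2,x_3\in\cO$ be distinct solutions, prime to $\gp$ and congruent mod $\gp^{v+1}$. The divided difference
$$
\sum_i\frac{P(x_i)}{\prod_{k\ne i}(x_i-x_k)}
$$
is congruent to $P''(x_1)/2$ mod $\gp^{v+1}$, so it has valuation $v$. Hence some $x_i-x_k$ has valuation at least $(m-v)/2$. Therefore, for $m>v$, the solutions in one class mod $\gp^{v+1}$ lie in at most two classes mod $\gp^{\lceil(m-v)/2\rceil}$. If $\gp$ is good, then $v=0$ and $P$ has at most $e$ roots mod $\gp$. If not, $\N\gp^{v+1}=O_e(1)$. In either case $Z\ll_e\N\gp^{n-\lceil m/2\rceil}$, and $\lceil m/2\rceil\ge n/5$. \fin

\begin{lema}\label{poisson}
Let $\gd\mid\gm$, $R=\N\gd$, $B\geq1$ and $\phi:(\cO/\gd)^*\to\cO/\gd$. Assume that, for all additive characters $\be_1,\be_2$ of $\cO/\gd$,
\begin{equation}\label{hyp}
\Bigl|\sum_{x\in(\cO/\gd)^*}\be_1(x)\be_2(\phi(x))\Bigr|\le BR\,\N\gf^{-1/2},
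\end{equation}
where $\gf$ is the largest ideal on which both characters are trivial. Then the number of pairs $\alpha,\beta\in\cO$ of norm at most $y$, with $\alpha$ prime to $\gd$ and $\beta\equiv\phi(\alpha)$, is at most $BQ^{o(1)}(y^2/R+R^{1/2})$.
\end{lema}

\pf Majorize the indicator function of the unit disc by a non-negative Schwartz function whose Fourier transform has compact support. By Poisson summation, the number of pairs is
$$
\ll\frac{y^2}{R^2}\sum_{\lambda_1,\lambda_2}\Bigl|\sum_x\exp\bigl(2\pi i\operatorname{Tr}(\lambda_1x+\lambda_2\phi(x))\bigr)\Bigr|\,,
$$
where $\lambda_i\in(\sqrt D\,\gd)^{-1}$ and $|\lambda_i|^2\ll1/y$. The pair $(0,0)$ contributes $O(y^2/R)$. For each $\gf\mid\gd$ there are $O(\N\gf^2/y^2)$ non-zero pairs in $(\sqrt D\,\gf)^{-1}$, since there are none unless $\N\gf\gg y$. So the pairs attached to $\gf$ contribute $O(B\N\gf^{3/2}/R)=O(BR^{1/2})$. \fin

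These lemmas would apply directly to a conjugation of bounded exponent $j>1$. There may be none, because $|G|$ can be divisible by all small primes. The next proposition gets around this.

For a prime $\ell$ that splits in $\K$, choose $\sigma_\ell\in\Gal(\overline\Q/\Q)$ that fixes the roots of unity of $\ell$-power order and raises those of order prime to $\ell$ to the $\ell$-th power. It fixes $\K$, which lies in the $|D|$-th cyclotomic field.

\begin{prop}\label{frob}
Let $\delta>0$ and $J\ge1$. If $Q$ is large in terms of $\delta$ and $J$, there is a split prime $\ell$ such that $\sigma_\ell,\sigma_\ell^2,\dots,\sigma_\ell^J$ are all $\delta$-mixing.
\end{prop}

\pf Let $G_\ell$ be the Sylow $\ell$-subgroup of $G$. Since $|G|\le Q$, one of the first $\lfloor2/\delta\rfloor+1$ split primes satisfies $|G_\ell|\le Q^{\delta/2}$. Let $1\le k\le J$, let $j$ be an exponent of $\sigma_\ell^k$, and put $e=\ell^k$. Then $e$ is bounded in terms of $\delta$ and $J$. If $x_\ell$ denotes the $\ell$-component of $x\in(\cO/\gd)^*$, then
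$$
x^j=x_\ell^{1-e}x^e,
$$
and $x_\ell$ takes at most $Q^{\delta/2}$ values.

Let $\phi(x)=u'x^e$ with $u'$ a unit. The sum in (\ref{hyp}) is $\varphi(\gd)/\varphi(\gf)\le R/\N\gf$ times the same sum mod $\gf$. By the Chinese remainder theorem and Lemma~\ref{local}(i), (\ref{hyp}) holds with $B=Q^{o(1)}$. We apply Lemma~\ref{poisson} for each value of $u'=ux_\ell^{1-e}$ and obtain (M1).

For (M2), split the sum according to the value of $x_\ell$. The indicator function of each value is an average of multiplicative characters multiplied by roots of unity. By Lemma~\ref{local}(ii), each part is at most $Q^{o(1)}R^{4/5}$. \fin

\section{Correlations of Galois conjugates and the order in average}

Fix $0<\delta<1/1000$. At $s=0$, formula (\ref{afe}) gives
\begin{equation}\label{dec}
L(\psi,1)M(0)=1+X(\psi)+X_0(\psi)+Y(\psi)\,.
\end{equation}
Here $Y=W\,T(0)M(0)$, the function $X_0$ is the part of $\sum c(\ga)\xi(\ga)\N\ga^{-1/2}$ with
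$$Q^{1/2-4\delta}<\N\ga\le Q^{1/2+4\delta},$$
and $X$ consists of the remaining terms with $\ga\ne\cO$. By Proposition~\ref{moll} and Lemma~\ref{family}(iv),
\begin{equation}\label{norms}
\|X\|\ll1\,,\qquad\|Y\|\ll1\,,\qquad\|X_0\|^2\ll\delta+1/\cL\,,
\end{equation}
with constants independent of $\delta$. We write $F^\sigma$ for the function $\psi\mapsto F({}^\sigma\psi)$.

\subsection{The two correlations}

Given $\sigma$ of exponent $j$ and $\gd\mid\gm$, let $\cN_\gd(y)$ be the number of pairs of integral ideals $\ga,\gb\in I(\gm)$ of norm at most $y$ with $\ga^j\sim_\gd\gb$. Condition (M1) improves on the trivial bound for $\cN_\gd(y)$ only when $y>Q^{1/2}$. We reach smaller $y$ by multiplying solutions, a device used for small elements of multiplicative subgroups in \cite{BKS}. It fails only near $y=Q^{1/2}$, which is why $X_0$ has been set aside.

\begin{prop}\label{corrX}
If $\sigma$ is $\delta$-mixing, then $|\langle X^\sigma\overline X\rangle|\le Q^{-\delta/400+o(1)}$.
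\end{prop}

\pf Let $R=\N\gd$. Since $\omega(\gm)\ll\cL$, each ideal class contains a prime $\gc\nmid\gm$ of norm $O(\cL^2)$. Fix one in each class. Suppose that $\ga\gc=\alpha\cO$, $\gb\gc'=\beta\cO$ and $\ga^j\sim_\gd\gb$. Then $\gc$ and $\gc'$ determine $\beta\alpha^{-j}$ mod $\gd$ up to $\cO^*$. So (M1) gives
\begin{equation}\label{count}
\cN_\gd(y)\le Q^{\delta+o(1)}(y^2/R+R^{1/2})\,.
\end{equation}

Split both copies of $X$ into dyadic ranges of norms. Consider a pair of ranges $(y'/2,y']$ and $(y/2,y]$ with $y'\le y$, in either order. We have $y=Q^\theta$ with
$$
1/200\le\theta\le0.92\,,\qquad|\theta-1/2|\ge3\delta\,.
$$
Recall that $|c(\ga)|\le Q^{o(1)}$. By (\ref{conj}) and Lemma~\ref{family}(ii), these ranges contribute at most
$$
Q^{o(1)}\max_{\gd\mid\gm}\frac RQ\,\frac{n_\gd}{\sqrt{yy'}}\,,
$$
where $n_\gd$ counts the pairs in them with $\ga^j\sim_\gd\gb$. Raising to the $j$-th power permutes the ray classes, so Lemma~\ref{family}(iii) gives $n_\gd\ll y'(1+y/R)$. If $R\le Q^{1-\delta}$, the term of $\gd$ is therefore $O((R+y)/Q)=O(Q^{-\delta})$.

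Assume that $R>Q^{1-\delta}$, so that $n_\gd\ll y'$. There is an integer $k\le200$ with
$$
1/2+3\delta\le k\theta\le1-3\delta\,.
$$
Indeed, take $k=1$ if $\theta>1/2$ and $k=2$ if $1/3\le\theta<1/2$. For $\theta<1/3$, the interval is longer than $\theta$. The product of $k$ pairs counted by $\cN_\gd(y)$ is counted by $\cN_\gd(y^k)$, and it arises in at most $Q^{o(1)}$ ways. Hence, by (\ref{count}),
$$
\cN_\gd(y)^k\le Q^{\delta+o(1)}y^k(Q^{-2\delta}+Q^{-3\delta})\,.
$$
Thus $n_\gd\le yQ^{-\delta/200+o(1)}$. The geometric mean of our two bounds is $\sqrt{yy'}\,Q^{-\delta/400+o(1)}$. It remains to sum over the $O(\cL^2)$ pairs of ranges. \fin

\begin{prop}\label{corrY}
If $\sigma$ is $\delta$-mixing, then $\langle Y^\sigma\overline Y\rangle\ll Q^{-1/20}$.
\end{prop}

\pf By the bounds for $V_0$, we can write $T(0)M(0)=\sum_{\gn\in I(\gm)}b(\gn)\xi(\gn)$, with coefficients independent of $\psi$ and $\sum|b(\gn)|\ll Q^{1/16+1/200}$. By (\ref{root}) and (\ref{conj}),
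$$
\langle Y^\sigma\overline Y\rangle\ll Q^{0.135-1}\sup_{\gn\in I(\gm)}\bigl|\langle\tau(\eta^j)\overline{\tau(\eta)}\,\xi(\gn)\rangle\bigr|\,.
$$
The sum over the $h$ characters with a given $\eta$ vanishes unless $\gn$ is principal. In that case we detect the condition on $\eta|_{\cO^*}$ by averaging over $\cO^*$. So the supremum is at most
$$
\frac h{|\Psi|}\max_{u\in G}\Bigl|\sum_{\eta\text{ primitive}}\eta(u)\tau(\eta^j)\overline{\tau(\eta)}\Bigr|\,.
$$
This sum factors over the prime powers $\gq$ exactly dividing $\gm$. The Gauss sum of an imprimitive character mod $\gq$ is $-1$ if $\gq$ is prime, and $0$ otherwise. By orthogonality, the factor at $\gq$ is
$$
\varphi(\gq)\sum_{x\in(\cO/\gq)^*}\be_\gq(x-ux^j)-\begin{cases}1&\text{if $\gq$ is prime,}\\0&\text{otherwise,}\end{cases}
$$
where $\be_\gq$ is the component of $\be$ at $\gq$. Expanding the product and using (M2), we bound it by $Q^{9/5+\delta+o(1)}$. By Lemma~\ref{family}(i), we obtain $|\langle Y^\sigma\overline Y\rangle|\le Q^{0.135-0.2+\delta+o(1)}$. \fin

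\subsection{Arbitrary conductors}

We can now prove (\ref{main}). Let $z(\gm)$ be the proportion of $\psi\in\Psi(\gm)$ with $L(\psi,1)=0$.

\begin{teo}\label{T1}
Let $\K$ be an imaginary quadratic field. As $\N\gm\to\infty$ through the ideals with $\Psi(\gm)\ne\emptyset$, one has $z(\gm)\to0$ and
$$
\sum_{\psi\in\Psi(\gm)}\ord_{s=1}L(\psi,s)=o(|\Psi(\gm)|)\,.
$$
\end{teo}

\pf Fix $\delta$ as above, put $J=\lceil1/\delta\rceil$ and take $\sigma=\sigma_\ell$ from Proposition~\ref{frob}. For a function $F$ on $\Psi$, let
$$
\cA F=\frac1J\sum_{k=1}^JF^{\sigma^k}.
$$
Since $\sigma$ permutes $\Psi$, we have $\|\cA F\|\le\|F\|$ and
$$
\|\cA F\|^2\le\frac{\|F\|^2}J+\max_{1\le k<J}|\langle F^{\sigma^k}\overline F\rangle|\,.
$$
If $L(\psi,1)=0$, then (\ref{shimura}) and (\ref{dec}) show that $\cA(X+X_0+Y)$ takes the value $-1$ at $\psi$. By (\ref{norms}) and Propositions~\ref{corrX} and~\ref{corrY},
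$$
z(\gm)\le3\bigl(\|\cA X\|^2+\|X_0\|^2+\|\cA Y\|^2\bigr)\ll\delta+o(1)\,.
$$
The implied constant does not depend on $\delta$, so $z(\gm)\to0$. Finally, $\langle r\rangle^2\le z(\gm)\langle r^2\rangle$, and Corollary~\ref{square} gives the second claim. \fin

We shall use Kato's theorem \cite[Corollary~14.3]{Ka}: if $L(A_f/\Q,1)\ne0$, then $A_f(\Q)$ is finite. By \cite[Theorem~1]{Shi}, this hypothesis is equivalent to $L(f,1)\ne0$.

\begin{coro}
For a proportion tending to $1$ of the newforms $f$ attached to $\Psi(\gm)$, the order of $L(f,s)$ at $s=1$ is invariant under Galois conjugation, and
$$\ord_{s=1}L(A_f/\Q,s)=\rank A_f(\Q)=0\,.$$
\end{coro}

Next we fix the abelian variety and vary the field. Let $\K_\gn$ be the ray class field of $\K$ mod $\gn$.

\begin{coro}\label{ray}
Let $g$ be a weight $2$ newform with CM by $\K$. As $\N\gn\to\infty$ through all integral ideals,
$$
\ord_{s=1}L(A_g/\K_\gn,s)=o([\K_\gn:\Q])\,.
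$$
If $E/\Q$ is an elliptic curve with CM by $\K$ and $\LL_m=\K(E[m])$, then $\ord_{s=1}L(E/\LL_m,s)=o([\LL_m:\Q])$ as $m\to\infty$.
\end{coro}

\pf For an abelian extension $\LL/\K$, we have
\begin{equation}\label{artin}
L(A_g/\LL,s)=\prod_{\psi_0}\prod_\chi L(\psi_0\chi,s)L(\psi_0\chi',s)\,.
\end{equation}
Here $\psi_0$ runs over the Hecke characters of the conjugates of $g$, $\chi$ runs over the characters of $\Gal(\LL/\K)$, $\chi'(\ga)=\chi(\overline\ga)$, and all the $L$-functions are primitive.

Let $\LL=\K_\gn$, and let $\gm_0$ be the conductor of $\psi_0$. The characters $\psi_0\chi$ are distinct elements of $\bigcup_{\gd\mid\gm_0\gn}\Psi(\gd)$. This set has $[\K_{\gm_0\gn}:\K]\ll_g[\K_\gn:\K]$ elements, and only boundedly many of them have conductor of bounded norm. By Theorem~\ref{T1}, the sum of their orders is $o([\K_\gn:\K])$. The same holds for the $\psi_0\chi'$, with $\overline\gn$ in place of $\gn$.

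By the theory of complex multiplication, $\LL_m$ is a subfield of bounded index of $\K_{m\gn_0}$ for some fixed $\gn_0$. The factors in (\ref{artin}) are entire, so the last claim follows. \fin

\subsection{Prime conductors and Mordell--Weil ranks}

To bound Mordell--Weil ranks we need a rate of convergence. When $\gm$ is essentially a rational prime, we can use more conjugations and can also treat $X_0$.

\begin{teo}\label{T2}
There is an absolute constant $\kappa>0$ such that $z(p\gm_0)\ll p^{-2\kappa}$ for every fixed ideal $\gm_0$ and all rational primes $p$ with $\Psi(p\gm_0)\neq\emptyset$. The implied constant depends on $\K$ and $\gm_0$.
\end{teo}

\pf Let $\gm=p\gm_0$ with $p$ large, and let $\delta=1/2000$. Now let $\cA F$ be the average of $F^\sigma$ over all of $\Gal(\overline\Q/\K)$. This is an orthogonal projection, and $\cA F^\sigma=\cA F$. As before,
$$z(\gm)\le3(\|\cA X\|^2+\|\cA X_0\|^2+\|\cA Y\|^2).$$

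There are at least $Q^{\delta/6}$ split primes $\ell\le Q^{\delta/5}$ not dividing $|G|$. For two distinct ones, an exponent of $\sigma_\ell\sigma_{\ell'}^{-1}$ acts on $G$ by $t^{\ell'}\mapsto t^\ell$. Apply Weil's bound to $at^{\ell'}+bt^\ell$ at the one or two primes above $p$, and the trivial bound at $\gm_0$. This gives (\ref{hyp}) for $\phi(x)=ux^j$ with $B\ll Q^{2\delta/5}$. So $\sigma_\ell\sigma_{\ell'}^{-1}$ is $\delta$-mixing. Averaging first over these $\sigma_\ell$, we deduce from (\ref{norms}) and Propositions~\ref{corrX} and~\ref{corrY} that
$$
\|\cA X\|^2+\|\cA Y\|^2\ll Q^{-\delta/500}.
$$

Next, $\|\cA X_0\|^2$ is the average of $\langle X_0^\sigma\overline{X_0}\rangle$ over $\sigma$. With $y=Q^{1/2+4\delta}$, Lemma~\ref{family}(ii) gives
$$
|\langle X_0^\sigma\overline{X_0}\rangle|\le Q^{-1/2+4\delta+o(1)}\sum_{\gd\mid\gm}\frac{\N\gd}Q\,\cN_\gd(y)\,.
$$
If $p\cO\nmid\gd$, then $\N\gd\ll Q^{1/2}$ and $\cN_\gd(y)\ll y^2/\N\gd$. These divisors contribute at most $Q^{-1/2+12\delta+o(1)}$. For the others, $\cN_\gd(y)\le\cN_{p\cO}(y)$.

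Let $C$ be the ray class group mod $p\cO$. Each class contains $O(1)$ ideals of norm at most $y$. Since $(\cO/p\cO)^*$ is generated by two elements, $C$ has at most $hd^2$ elements of order $d$. So the ideals $\ga$ of order at most $Q^{1/10}$ contribute $O(Q^{3/10})$ to $\cN_{p\cO}(y)$.

Suppose that $\ga$ has order $d>Q^{1/10}$. Let $n$ be the number of ideals of norm at most $y$ whose class lies in the subgroup generated by $\ga$. Multiplying them in pairs and using Lemma~\ref{family}(iii), we find $n^2\le dQ^{8\delta+o(1)}$. As $\sigma$ varies, $\ga^j$ is uniformly distributed over at least $\varphi(d)/2$ classes of that subgroup. So $\ga$ contributes in average at most $2n/\varphi(d)\le Q^{4\delta-1/20+o(1)}$.

Altogether, $\|\cA X_0\|^2\le Q^{12\delta-1/20+o(1)}$. As $Q\asymp p^2$, we may take $\kappa=\delta/500$. \fin

\begin{coro}
Let $g$ be a weight $2$ newform with CM by $\K$, let $\gn_0$ be an ideal, and let $\LL=\K_{p\gn_0}$ with $p$ prime. Then
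$$
\ord_{s=1}L(A_g/\LL,s)+\rank A_g(\LL)\ll_{g,\gn_0}p^{2-\kappa}.
$$
In particular, $\rank E(\K(E[p]))\ll_Ep^{2-\kappa}$ for every elliptic curve $E/\Q$ with CM by $\K$.
\end{coro}

\pf The characters in (\ref{artin}) have conductor dividing $p$ times a fixed ideal, and each occurs at most $2\dim A_g$ times. Only $O(p)$ of them have conductor not divisible by $p\cO$. By Theorem~\ref{T2}, $O(p^{2-2\kappa})$ factors vanish at $s=1$. Each does so to order $O(\log p)$, which gives the analytic bound.

By (\ref{artin}) and Faltings' isogeny theorem, $\Res_{\LL/\Q}(A_g)$ is isogenous to a product of varieties $A_f$ attached to these characters. Those with $L(f,1)\ne0$ have rank $0$ by Kato's theorem. The others have total dimension $O(p^{2-2\kappa})$. So it suffices to show that $\rank A_f(\Q)\le p^{o(1)}\dim A_f$ for each factor.

Suppose that $f$ comes from $\psi_0\chi$ or $\psi_0\chi'$, with $\chi$ of order $d$. Conjugating over the field generated by $\K$ and the values of $\psi_0$, we see that $\dim A_f\gg\varphi(d)$. Let $\M/\K$ be the cyclic extension cut out by $\chi$, and let $\M'=\M(A_g[2])$. Then $A_f$ is a factor of $\Res_{\M/\Q}(A_g)$, and $2$-descent gives
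$$
\rank A_f(\Q)\le\rank A_g(\M')\ll[\M':\Q]+\log h(\M')\ll d\log p\,.
$$
The last step bounds the class number $h(\M')$ by Minkowski's theorem and the conductor-discriminant formula. Since $d\ll p^2$, we have $d\le p^{o(1)}\varphi(d)$, and the claim follows. \fin

\begin{rem}\label{nonCM}
Theorem~\ref{T1} does not exclude individual zeros, and self-dual characters with root number $-1$ do give zeros. The proof also uses that $|\Psi|$ is about as large as the level. The twists of a non-CM newform by the characters mod $q$ form a family of size about $q$ and level about $q^2$. There the two sums in (\ref{afe}) cannot both be shorter than the family, and we have not proved the analogue of Theorem~\ref{T1} for every $q$.
\end{rem}

\end{document}
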